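# A proof of the Barker–Larman conjecture on centrally symmetric sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K,L\subset\mathbb R^n$, $n\ge3$, be convex bodies with $L\subset\operatorname{int}K$. We prove that if every supporting hyperplane of $L$ cuts $K$ in a centrally symmetric section, then $K$ is an ellipsoid. This was conjectured by Barker and Larman in 2001. We assume no smoothness, strict convexity or symmetry of either body.

## 1. Introduction

A *convex body* is a compact convex set with nonempty interior. We prove the following conjecture of Barker and Larman [3].

**Theorem 1.** *Let $n\ge 3$, and let $K,L\subset\mathbb R^n$ be convex bodies with $L\subset\operatorname{int}K$. If $K\cap H$ is centrally symmetric for every supporting hyperplane $H$ of $L$, then $K$ is an ellipsoid.*

### Previous results

The conjecture is modelled on the False Centre Theorem of Aitchison, Petty and Rogers [1] and Larman [7]. That theorem says that if all hyperplane sections of $K$ through a point are centrally symmetric, then either $K$ is symmetric about that point or $K$ is an ellipsoid. The conclusion of Theorem 1 was known under each of the following extra hypotheses.

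- The centre of every section belongs to $L$ (Olovianishnikov [10], as formulated in [9]).
- Every section is an ellipsoid (Bianchi and Gruber [5]).
- $K$ is centrally symmetric and strictly convex, and $L$ is a ball that misses the centre of $K$ and satisfies a condition keeping it away from $\partial K$ (Morales-Amaya [9]).

For centrally symmetric $K\subset\mathbb R^3$, Montejano and Morales-Amaya [8] proved a related theorem for certain continuous families of planes, assuming that those through the centre cut ellipses. The conjecture is listed as open in Zawalski's 2026 paper [12]. To our knowledge, Theorem 1 is new even when $n=3$, $K$ is smooth and $L$ is a ball.

We do not address the problem from [3] about volumes of sections, or the broader conjecture from [5] about arbitrary continuous families of hyperplanes.

### Method

We start from the idea that Berger [4] and Fierobe [6] use for billiard caustics. The cone tangent to a caustic is invariant under an involution that depends on its apex. Differentiating this invariance with respect to the apex gives a linear equation for the tangent planes of the cone.

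We apply the dual argument to sections and their central symmetries, and obtain equation (13) below. In the dual billiard situation, the centre of the involution is the point where the plane touches $L$. In that case our equation essentially forces the section to be an ellipse.

In general the two points differ, and there is no local rigidity. For example, the plane $x=mz+1/m$ cuts the convex body
$$x^2+y^2+z^2+z^4-2z\le1$$
in the centrally symmetric set $y^2+(1+m^2)z^2+z^4\le 1-m^{-2}$. By rotation, every tangent plane of the paraboloid $x^2+y^2=4z$ near its vertex cuts a symmetric section.

The main new ingredient is an inequality for planar convex bodies (Section 2). Combined with the differentiated symmetry (Section 3), it shows that the Blaschke–Santaló deficit of a section cannot decay to zero while the plane moves towards smaller sections. A descent argument then produces an open set of elliptic sections (Sections 4 and 5), and these determine $K$ (Section 6).

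We use the following standard facts; see [11].

- **Blaschke–Santaló.** An origin-symmetric planar convex body $B$ satisfies $|B||B^\circ|\le\pi^2$, with equality exactly for ellipses. Here $|\cdot|$ is area and $B^\circ$ is the polar body.
- **Brunn–Minkowski.** The square root of the area of parallel sections of a convex body in $\mathbb R^3$ is concave on its support. If it is constant over a slab, the part of the body in that slab is a possibly oblique cylinder. Also, $|S|\le|\frac12(S-S)|$ for planar convex sets $S$.
- **Anderson–Klee [2].** The boundary points of a convex body in $\mathbb R^3$ with more than one supporting plane form a set of $\sigma$-finite one-dimensional Hausdorff measure.

## 2. An inequality for planar convex bodies

Let $B\subset\mathbb R^2$ be an origin-symmetric convex body, and put
$$I(B)=\log\frac{\pi^2}{|B||B^\circ|}\ge 0 .$$

A *contact pair* is a pair $(X,\theta)\in\partial B\times\partial B^\circ$ with $\theta\cdot X=1$. The contact pairs form a closed Lipschitz curve. It carries the measures
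$$d\sigma=|\det(X,dX)|,\qquad d\sigma^*=|\det(\theta,d\theta)|,$$
of total masses $2|B|$ and $2|B^\circ|$. Write $\langle f\rangle$ and $\langle f\rangle^*$ for the corresponding mean values, and set
$$D(f)=\langle f\rangle^*-\langle f\rangle .$$
These means are invariant under linear changes of coordinates. For any matrix $M$, the divergence theorem on $B$ and on $B^\circ$ gives
$$\langle\theta\cdot MX\rangle=\langle\theta\cdot MX\rangle^*=\tfrac12\operatorname{tr}M. \tag{1}$$

Write $X=(x,y)$ and $\theta=(p,r)$, so that $xp+yr=1$. Call $B$ *normalized* if
$$(1,0)\in\partial B,\qquad B\subset\{|x|\le1\},\qquad |B|=|B^\circ| .$$
Then $|x|,|p|\le1$. Hence the function
$$\psi=r/y,$$
defined where $y\ne0$, is nonnegative.

Let $B$ be normalized, and let $(0,b)\in\partial B$ with $b>0$. Then $B$ contains $(\pm1,0)$ and $(0,\pm b)$. Every vertical chord meets the $x$-axis and has length at most $2b$, so $B\subset[-1,1]\times[-2b,2b]$. Thus $2b\le |B|\le 8b$ and $1/b\le|B^\circ|\le4/b$, which gives
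$$\tfrac18\le b^2\le2,\qquad x^2+y^2\le9\ \text{ on }B. \tag{2}$$
In particular, the normalized bodies form a compact family. Its only ellipse is the unit disc.

**Proposition 2.** *For every $\beta_0>1$ there is a constant $C$ such that, if $B$ is normalized, $\psi$ is bounded and $\beta\ge\beta_0$, then*
$$D\big((\beta^2x^2-1)\psi\big)\ge -C\,I(B).$$
*The constant does not depend on the bound for $\psi$.*

*Proof.* Since $\psi$ is bounded, $B$ has a unique supporting line at each of $(\pm1,0)$. We work on the arc $\Gamma$ of contact pairs with $y>0$, oriented so that $x$ is nondecreasing. Means of even functions can be computed on $\Gamma$.

From $\theta\cdot dX=X\cdot d\theta=0$ we get
$$dx=r\,d\sigma,\qquad dy=-p\,d\sigma,\qquad dp=y\,d\sigma^*,\qquad dr=-x\,d\sigma^* .$$
The two measures have equal mass on $\Gamma$. So if $f_1\,d\sigma+f_2\,d\sigma^*$, with $f_1,f_2$ bounded, is the differential of a function tending to $0$ at both ends of $\Gamma$, then $\langle f_1\rangle+\langle f_2\rangle^*=0$. We use this repeatedly.

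Put
$$\kappa=1-x^2,\qquad \delta=p-x,\qquad \gamma=\frac{\kappa}{y^2},\qquad \Delta=\frac{\delta}{y^2}=\gamma p-x\psi .$$
We have $1-|x|\le 1-xp=\psi y^2$, so $0\le\gamma\le2\psi$. Thus $\gamma$ and $\Delta$ are bounded. Direct differentiation gives
$$y\,d\gamma=2\Delta\,d\sigma,\qquad y\,d\psi=p\psi\,d\sigma-x\,d\sigma^* .$$

Next let $S=\kappa\delta-\frac12x\delta^2$, viewed as a function of $x$ and $p$. Then
$$S_p=\kappa-x\delta=yr,\qquad S_x=-\kappa-x\delta-\tfrac12\delta^2,\qquad yrS_x+pS=-\kappa yr+\tfrac12\delta^2 .$$
Therefore $W=S/y=\frac12y^3\Delta(\gamma+\psi)$ satisfies
$$dW=yr\,d\sigma^*-\gamma yr\,d\sigma+\tfrac12y^2\Delta^2\,d\sigma,\qquad W\,d\gamma=(\kappa+yr)\Delta^2\,d\sigma. \tag{3}$$

*Step 1: a formula for $D(x^2\psi)$.* By (1), $\langle yr\rangle=\langle yr\rangle^*=\frac12$. Since $\gamma yr=\kappa\psi$, integrating $dW$ gives
$$\langle\kappa\psi\rangle=\tfrac12+\tfrac12\langle y^2\Delta^2\rangle .$$
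Also, $d(xy\psi^2)=\psi^2d\sigma-2x^2\psi\,d\sigma^*$, so $\langle x^2\psi\rangle^*=\frac12\langle\psi^2\rangle$. Hence
$$D(x^2\psi)=\tfrac12\langle\psi^2\rangle-\langle\psi\rangle+\langle\kappa\psi\rangle=\tfrac12\big\langle(\psi-1)^2+y^2\Delta^2\big\rangle\ge0. \tag{4}$$

*Step 2: a Hardy-type inequality.* We have $x\psi-p=(\gamma-1)p-\Delta$ and
$$d\big(py(\gamma-1)^2\big)=(\gamma-1)^2(y^2d\sigma^*-p^2d\sigma)+4(\gamma-1)p\Delta\,d\sigma .$$
It follows that
$$\langle(x\psi-p)^2\rangle=\langle\Delta^2\rangle+\tfrac12\langle(\gamma-1)^2p^2\rangle+\tfrac12\langle(\gamma-1)^2y^2\rangle^*\ge\langle\Delta^2\rangle .$$
On the other hand, $x\psi-p=x(\psi-1)-y(y\Delta)$. By Cauchy–Schwarz, (2) and (4),
$$\langle\Delta^2\rangle\le18\,D(x^2\psi). \tag{5}$$

*Step 3: a Poincaré inequality.* Let $d\nu=y\,dx=yr\,d\sigma$, with total mass $|\nu|$. Let $\bar\gamma=2\langle\gamma yr\rangle$ be the $\nu$-mean of $\gamma$. We claim that
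$$\langle(\gamma-\bar\gamma)^2yr\rangle\le2\langle\kappa\Delta^2\rangle. \tag{6}$$
We follow the standard proof of the variance bounds of Chernoff and Cacoullos.

Use $\zeta=x/y\in\mathbb R$ as a coordinate on the upper half of $\partial B$. Then $d\zeta=d\sigma/y^2$ and $d\gamma/d\zeta=2y\Delta$. Since $\zeta\,d\nu=x\,dx$,
$$\int_{\zeta>w}\zeta\,d\nu=-\int_{\zeta<w}\zeta\,d\nu=\tfrac12\kappa(w).$$
By Cauchy–Schwarz and Fubini,
$$\begin{aligned}
\int(\gamma-\bar\gamma)^2d\nu&=\frac1{|\nu|}\iint_{s<t}(\gamma(t)-\gamma(s))^2\,d\nu(s)\,d\nu(t)\\
&\le\frac1{|\nu|}\int\gamma'(w)^2\iint_{s<w<t}(t-s)\,d\nu(s)\,d\nu(t)\,dw\\
&=\tfrac12\int\kappa(w)\gamma'(w)^2\,dw=2\int\kappa\Delta^2d\sigma .
\end{aligned}$$
This proves (6).

*Step 4: conclusion.* By the definition of $\bar\gamma$, we have $D(-\kappa\psi)=-\langle(\gamma-\bar\gamma)yr\rangle^*$. Integrating $d((\gamma-\bar\gamma)W)$ with the help of (3) gives
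$$D(-\kappa\psi)=-\langle(\gamma-\bar\gamma)^2yr\rangle+\big\langle\Delta^2\big(\tfrac12(\kappa-\bar\gamma y^2)+\kappa+yr\big)\big\rangle .$$
By (6) and (5),
$$D(-\kappa\psi)\ge-18\,\varepsilon(B)\,D(x^2\psi),\qquad \varepsilon(B):=\sup_\Gamma\big|yr-\tfrac12(\kappa+\bar\gamma y^2)\big| . \tag{7}$$

On $\Gamma$ we have $y\ge b(1-|x|)$ and $r\le1/b$. Thus $\kappa/y\le2/b$ and $0\le\kappa\psi\le16$. In particular,
$$D(-\kappa\psi)\ge-16. \tag{8}$$

Suppose that $I(B)\to0$ along a sequence of normalized bodies. By compactness, $B$ tends to the unit disc, so $\theta-X\to0$ uniformly over contact pairs. By dominated convergence,
$$\bar\gamma=\frac2{|B|}\int_{-1}^1\frac{\kappa}{y}\,dx\to1 .$$
Hence $\varepsilon(B)\to0$. Choose $I_0>0$ so that $I(B)\le I_0$ implies $18\varepsilon(B)\le\beta_0^2-1$. Now
$$D\big((\beta^2x^2-1)\psi\big)=(\beta^2-1)D(x^2\psi)+D(-\kappa\psi).$$
If $I(B)\le I_0$, this is nonnegative by (4) and (7). Otherwise it is at least $-16\ge-16\,I(B)/I_0$, by (4) and (8). ∎

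We also need a simple criterion for ellipses.

**Lemma 3.** *Let $B_0$ be an origin-symmetric planar convex body that is not an ellipse. There is $C$ such that, for all origin-symmetric convex bodies $B$ sufficiently close to $B_0$ and all $2\times2$ matrices $A$,*
$$\|A\|\le C\,\|\det(X,A\theta)\|_{L^\infty(\sigma)} .$$

*Proof.* Normals converge at smooth points of $\partial B_0$. So if the lemma fails, compactness gives $A\ne0$ with $\det(X,A\theta)=0$ for $\sigma$-almost every contact pair of $B_0$.

If $A$ had rank one, almost all normals would lie in the line $\ker A$, which is impossible. So $A$ is invertible, and $\theta$ is parallel to $A^{-1}X$ almost everywhere. Let $J$ be the rotation by $\pi/2$. The gauge of $B_0$ is Lipschitz and has zero derivative along the field $JA^{-1}X$ almost everywhere. Thus $B_0$ is invariant under the nontrivial group $\exp(tJA^{-1})$. This group is bounded, hence conjugate to the rotation group. So $B_0$ is an ellipse, a contradiction. ∎

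## 3. Differentiating the symmetry

From now until the last step of Section 6, $n=3$ and $K,L$ satisfy the hypotheses of Theorem 1. Let $h$ be the support function of $L$. For $u\in S^2$ put
$$H_u=\{P:P\cdot u=h(u)\},\qquad B_u=K\cap H_u,\qquad V(u)=\operatorname{vol}\{P\in K:P\cdot u\ge h(u)\}.$$
Let $c(u)$ be the centre of $B_u$, and let $I(u)=I(B_u-c(u))$.

Every $H_u$ meets $\operatorname{int}K$. By compactness, there is $\rho>0$ such that $K$ contains the ball of radius $\rho$ about each $c(u)$. The map $u\mapsto B_u$ is Lipschitz in the Hausdorff metric, and $c$, $V$, $I$ are Lipschitz.

Fix $u$. Affine coordinates $(X,z)\in\mathbb R^2\times\mathbb R$ are *adapted* to $u$ if $H_u=\{z=0\}$, $c(u)=0$ and $L\subset\{z\le0\}$. In such coordinates write $B=B_u$ and $F=L\cap H_u\subset\operatorname{int}B$. The nearby supporting planes of $L$ are
$$z=g(\xi)-\xi\cdot X,\qquad g(\xi)=\max_{(Y,z)\in L}(\xi\cdot Y+z),\qquad \xi\in\mathbb R^2 . \tag{9}$$

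A *variation in direction* $e\in\mathbb R^2$ is a family $\xi=se+o(s)$ with $s\downarrow0$. On bounded sets, its planes are
$$z=s\,\ell_e(X)+o(s),\qquad \ell_e(X)=h_F(e)-e\cdot X,$$
where $h_F$ is the support function of $F$. Primes will denote right derivatives. In volume-preserving coordinates,
$$V'=-\int_B\ell_e=-|B|\,\ell_e(0). \tag{10}$$

For $\theta\in\partial B^\circ$, let $Q(\theta)$ be the set of numbers $k$ such that $\theta\cdot Y\le1+kz$ for all $(Y,z)\in K$. This is a nonempty compact interval, which we write as
$$Q(\theta)=[q(\theta)-j(\theta),\,q(\theta)+j(\theta)].$$
In Euclidean coordinates it lies in $[-1/\rho,1/\rho]$. Let $q_{\rm ev}$ and $q_{\rm od}$ be the even and odd parts of $q$. Put
$$m_e(X,\theta)=\min_{k\in Q(\theta)}k\,\ell_e(X)=q(\theta)\ell_e(X)-j(\theta)|\ell_e(X)| .$$

Call a contact pair *simple* if $\theta$ is the only normal at $X$, or if $X$ is the only contact point of $\theta$. All but countably many pairs are simple. The first alternative holds $\sigma$-almost everywhere, and the second holds $\sigma^*$-almost everywhere.

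**Lemma 4.** *Under a variation in direction $e$, the $X$-coordinate of the centre has a right derivative $v_e$. Every simple pair satisfies*
$$m_e(X,\theta)-m_e(-X,-\theta)=2\,\theta\cdot v_e . \tag{11}$$
*Moreover, $I'=2D(\Phi_e)$, where $\Phi_e=\frac12\big(m_e(X,\theta)+m_e(-X,-\theta)\big)$.*

*Proof.* Let $B_s$ be the projection of the varied section to the $X$-plane, and let $c_s=O(s)$ be its centre. Pass to a sequence along which $c_s/s\to v$.

Suppose that $\theta$ is the only normal at $X$. The subdifferential of the gauge of $K$ at $(X,0)$ is $\{(\theta,-k):k\in Q(\theta)\}$. For bounded $t$, the gauge at the point of the varied plane above $(1+st)X+c_s$ is therefore
$$1+s\big(t+\theta\cdot v-m_e(X,\theta)\big)+o(s).$$
So the radial function of $B_s-c_s$ at $X$ equals
$$1+s\big(m_e(X,\theta)-\theta\cdot v\big)+o(s). \tag{12}$$

Now suppose that $X$ is the only contact point of $\theta$. We show that the support function of $B_s-c_s$ at $\theta$ also equals (12). The function $\varphi(z)=\max\{\theta\cdot Y:(Y,z)\in K\}$ is concave, with superdifferential $Q(\theta)$ at $0$. Maximizers of $\theta$ on $B_s$ tend to $X$, so
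$$h_{B_s}(\theta)\le\varphi\big(s\ell_e(X)+o(s)\big)=1+s\,m_e(X,\theta)+o(s).$$
For the reverse bound, fix $\epsilon>0$ and take points of $K$ realizing $\varphi$ at the two heights $s(\ell_e(X)\pm\epsilon)$. They tend to $(X,0)$, so for small $s$ they lie on opposite sides of the varied plane. The segment joining them meets that plane, whence
$$h_{B_s}(\theta)\ge1+s\,m_e(X,\theta)-C\epsilon s-o(s).$$
Letting $\epsilon\to0$ proves the assertion.

Since $B_s-c_s$ is origin-symmetric, (12) yields (11) with $v$ in place of $v_e$. This determines $v$, so $c_s/s$ converges. It also shows that (12) equals $1+s\Phi_e+o(s)$.

The area of $B_s-c_s$ is half the $\sigma$-integral of its squared radial function. The area of its polar is half the $\sigma^*$-integral of the $(-2)$-th power of its support function. By dominated convergence, the logarithmic derivatives of these areas are $2\langle\Phi_e\rangle$ and $-2\langle\Phi_e\rangle^*$. ∎

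The next lemma removes the terms caused by nonsmoothness of $K$.

**Lemma 5.** *For every $a\in F$ there is a matrix $A$ such that*
$$q_{\rm od}(\theta)\,a-q_{\rm ev}(\theta)\,X=A\theta\qquad\sigma\text{-a.e.}, \tag{13}$$
*and $v_e=A^{T}e$ whenever $e\cdot a=h_F(e)$. If $F$ has more than one point, then (13) also holds with $a=0$, for some matrix $A$.*

*Proof.* For each simple pair, consider the function
$$f(e)=j(\theta)|\ell_e(X)|-j(-\theta)|\ell_e(-X)|,\qquad e\in S^1 .$$
By (11),
$$f(e)=2\big(h_F(e)\,q_{\rm od}(\theta)-(e\cdot X)\,q_{\rm ev}(\theta)-\theta\cdot v_e\big). \tag{14}$$
So these functions span a space of dimension at most five. Each is differentiable outside a countable set. Choosing a basis among them, we find a single countable set $\Xi\subset S^1$ outside which all of them, and $h_F$, are differentiable.

Each line $\{\ell_e=0\}$ meets $F\subset\operatorname{int}B$, so it meets $\partial B$ in two points. Discard the countably many $X\in\partial B$ that lie on such a line with $e\in\Xi$. For any remaining $X$, the function $e\mapsto\ell_e(X)$ has exactly two zeros on $S^1$. Its derivative at each zero is nonzero, because $X\notin F$.

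If $j(\theta)>0$, differentiability of $f$ forces $\ell_e(-X)=0$ at both zeros. Then $e\cdot X=h_F(e)=0$ at both, so $F\subset\mathbb RX$. If $F\neq\{0\}$, this can happen for at most two points $X$. So in that case $j=0$ $\sigma$-almost everywhere. If $F=\{0\}$, then $f(e)=(j(\theta)-j(-\theta))|e\cdot X|$, and differentiability forces $f=0$. In both cases, $f\equiv0$ for $\sigma$-almost every pair.

Let $T$ be the set of affine functions $\ell(X)=\alpha-\xi\cdot X$ for which there is a vector $v(\ell)$ with
$$\alpha\,q_{\rm od}-(\xi\cdot X)\,q_{\rm ev}=\theta\cdot v(\ell)\qquad\sigma\text{-a.e.}$$
Then $T$ is a vector space, and $v(\ell)$ is unique and linear in $\ell$. By (14), $T$ contains every $\ell_e$, and $v(\ell_e)=v_e$.

If $F=\{a\}$, then $T$ contains all the functions $\xi\cdot(a-X)$. If $F$ has more than one point, then $h_F$ is not linear, so $T$ contains all affine functions. In either case, define $A$ by $A^T\xi=v(\xi\cdot(a-X))$. ∎

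Let $U$ be the set of $u\in S^2$ such that some section of $K$ parallel to $H_u$, on the same side as $L$, has larger area than $B_u$. Define $U'$ in the same way using the other side. By Brunn–Minkowski, $U$ and $U'$ are disjoint open sets.

We shall use the following bound on chords. Let $(X,\theta)$ be a contact pair, $k\in Q(\theta)$ and $k'\in Q(-\theta)$. Adding the two defining inequalities at the endpoints of a chord shows that a chord of $K$ parallel to $(X,0)$ at height $z$ has length at most
$$\big(2+(k+k')z\big)|X| . \tag{15}$$

**Lemma 6.** *Suppose that $B_u$ is not an ellipse. Then exactly one of the following holds.*

**(a)** *$u\notin U\cup U'$, and every chord of $B_u$ through $c(u)$ is a longest chord of $K$ in its direction.*

**(b)** *$F=\{a\}$ with $a\ne0$. There are linear coordinates on the $X$-plane in which $B$ is normalized, $\psi$ is bounded, and $a=(1/\beta,0)$ with $\beta>1$. There is $\lambda\ne0$ such that $j=0$ and $q_{\rm ev}=\lambda\psi$ at all simple pairs with $y\neq0$. We have $u\in U$ if $\lambda<0$, and $u\in U'$ if $\lambda>0$. For every variation,*
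$$I'=-2\lambda\,\ell_e(0)\,D\big((\beta^2x^2-1)\psi\big). \tag{16}$$

*Proof.* Suppose first that $q_{\rm ev}=0$ $\sigma$-almost everywhere. By taking limits, for every $X\in\partial B$ we find $\theta,k,k'$ as in (15) with $k+k'=0$. This proves the assertion about chords. Each parallel section $S$ then satisfies $\frac12(S-S)\subset B$, so $|S|\le|B|$. Thus (a) holds.

Suppose now that $q_{\rm ev}$ is not $\sigma$-almost everywhere zero. Equation (13) cannot hold with $a=0$, since Lemma 3 would give $A=0$ and hence $q_{\rm ev}=0$. So, by Lemma 5, $F=\{a\}$ with $a\ne0$, and $v_e$ is linear in $e$.

For every simple pair, the left side of (14) is now even in $e$ and the right side is odd. So both vanish. In particular,
$$j(\theta)|e\cdot(a-X)|=j(-\theta)|e\cdot(a+X)|\qquad\text{for all }e.$$
This gives $j(\pm\theta)=0$ unless $X\in\mathbb Ra$.

Let $y$ be a nonzero linear form vanishing at $a$. The vanishing of the right side of (14) for $e\perp a$ gives a vector $w\ne0$ with
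$$y\,q_{\rm ev}=\theta\cdot w$$
at all simple pairs. Let $X_0=\beta a\in\partial B$, where $\beta>1$. Since $q_{\rm ev}$ is bounded, both one-sided normals at $X_0$ annihilate $w$. So $B$ has a unique supporting line at $X_0$, and it is parallel to $w$.

Choose coordinates with $X_0=(1,0)$ and $w$ vertical, and scale the vertical axis so that $|B|=|B^\circ|$. Then $B$ is normalized and $q_{\rm ev}=\lambda\psi$ with $\lambda\neq0$. Since simple pairs are dense, $\psi$ is bounded.

The radial computation in Lemma 4 also applies to the parallel planes $z=\pm s$. It shows that, whenever $j=0$ $\sigma$-almost everywhere,
$$\frac{d}{ds}\Big|_{s=0}|K\cap\{z=s\}|=2|B|\langle q_{\rm ev}\rangle . \tag{17}$$
Since $\langle\psi\rangle>0$, this gives the assertion about $U$ and $U'$.

Finally, take $e$ with $\ell_e=1-\beta x$ in (14). This gives a vector $v$ such that $q_{\rm od}=\beta x\,q_{\rm ev}+\theta\cdot v$ at all simple pairs. A general $\ell_e$ has the form $\omega(1-\beta x)+\tilde\omega y$, where $\omega=\ell_e(0)$. Hence, almost everywhere for both measures,
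$$\begin{aligned}
\Phi_e&=\omega\,q_{\rm ev}+(\tilde\omega y-\omega\beta x)\,q_{\rm od}\\
&=-\lambda\omega(\beta^2x^2-1)\psi+\tilde\omega\beta\lambda\,xr+(\tilde\omega y-\omega\beta x)\,\theta\cdot v .
\end{aligned}$$
The last two terms are bilinear in $X$ and $\theta$, so $D$ annihilates them by (1). Lemma 4 now gives (16). ∎

## 4. Critical points of the cap volume

**Proposition 7.** *If $B_{u_*}$ is not an ellipse and $c(u_*)\in L$, then $V(u)\le V(u_*)$ for all $u$ near $u_*$.*

*Proof.* Use Euclidean coordinates adapted to $u_*$, and index the nearby planes by $\xi$ as in (9). The function $g$ is convex, and $g\ge g(0)=0$ because $0\in L$. Let $c(\xi)\in\mathbb R^2$ be the $X$-coordinate of the centre of the section, so that $c(0)=0$.

The coordinates $(X-c(\xi),\,z-g(\xi)+\xi\cdot X)$ preserve volume and are adapted to the plane $\xi$. In these coordinates $F=\partial g(\xi)-c(\xi)$, where $\partial g$ is the subdifferential. Also, $q$ is bounded uniformly for small $\xi$.

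Let $a\in\partial g(\xi)$. Equation (13) gives
$$\det(X,A\theta)=q_{\rm od}\det(X,a-c(\xi)).$$
By Lemmas 3 and 5, there are $0<r_0\le1$ and $C>0$ such that, for $|\xi|\le r_0$, the one-sided directional derivatives satisfy
$$|c'(\xi;e)|\le C\,|a-c(\xi)|\,|e|\qquad\text{whenever }a\in\partial g(\xi)\text{ and }a\cdot e=g'(\xi;e). \tag{18}$$

We claim that
$$|c(\xi)|\le \exp(4C)\,g(\xi)\qquad\text{for }|\xi|\le r_0. \tag{19}$$
Fix $\eta>0$ and put
$$G(\xi)=g(\xi)+\eta|\xi|,\qquad \varphi(\xi)=\log\Big(1+\frac{|c(\xi)|}{\eta}\Big)-\frac{2C}{\eta}\,G(\xi).$$
For $\xi\ne0$, let $w=a+\eta\xi/|\xi|$, with $a\in\partial g(\xi)$, be the element of least norm in $\partial G(\xi)$. Minimality gives
$$G'(\xi;-w)=-|w|^2,\qquad g'(\xi;-w)=-a\cdot w .$$
Since $a\cdot\xi\ge g(\xi)\ge0$, we also have $w\cdot\xi>0$ and $|w|\ge\max(|a|,\eta)$. So (18) yields
$$\varphi'(\xi;-w)\ge-\frac{C(|w|+|c|)|w|}{\eta+|c|}+\frac{2C|w|^2}{\eta}\ge\frac{C|w|^2}{\eta}>0 .$$
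The direction $-w$ decreases $|\xi|$. Hence the maximum of $\varphi$ on the closed disc $|\xi|\le r_0$ is attained at $0$, and $\varphi\le0$ on that disc. For $\eta>g(\xi)$ this gives $|c(\xi)|\le\exp(4C)\eta$. Letting $\eta\downarrow g(\xi)$ proves (19).

Now let $|e|=1$. By convexity, $g'(se;e)\ge g(se)/s$. By (10) and (19), the right derivative of $V$ along the ray $\xi=se$ is
$$-|B|\big(g'(se;e)-c(se)\cdot e\big)\le-|B|\big(s^{-1}-\exp(4C)\big)g(se).$$
This is nonpositive for $0<s<\min(r_0,\exp(-4C))$, which proves the proposition. ∎

## 5. The descent

**Proposition 8.** *For every $u\in U$, the section $B_u$ is an ellipse.*

*Proof.* Suppose that the open set $\Omega=\{u\in U:I(u)>0\}$ is nonempty. At each $u\in\Omega$, Lemma 6(b) holds with $\lambda<0$. Let $a(u)$ be the unique point of $L\cap H_u$. We use Euclidean adapted coordinates, apart from the linear change of $X$ made in Lemma 6.

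*Step 1: a monotone quantity.* Since $a\in L$ and $\beta a\in\partial K$,
$$\beta\ge\beta_0:=1+\operatorname{dist}(L,\partial K)/\operatorname{diam}K>1 .$$
At $X=(0,b)$ we have $\psi=b^{-2}\ge\frac12$. Since $|q_{\rm ev}|\le1/\rho$, it follows that $|\lambda|\le2/\rho$.

Consider a variation at a point of $\Omega$ with $\omega=\ell_e(0)\ge0$. Proposition 2, (16) and (10) give
$$(\log I)'\ge-C\omega,\qquad V'\le-\pi\rho^2\omega,$$
where $C$ depends only on $K$ and $L$. Hence there is a constant $C_0>0$ such that
$$\Psi=\log I-C_0V$$
has nonnegative right derivative under every such variation.

*Step 2: one descent step.* We show that there is $\epsilon_0>0$ such that, for every $u\in\Omega$, some $\hat u\in\Omega$ satisfies
$$\Psi(\hat u)\ge\Psi(u),\qquad V(\hat u)\le V(u)-\epsilon_0|a(u)-c(u)|^2. \tag{20}$$

Let $X_0$ be the point where the ray from $c(u)$ through $a(u)$ meets $\partial B_u$. Let $t,e\in u^\perp$ be a unit tangent vector and the outer unit normal of $B_u$ at $X_0$. Put $u_s=u\cos s+e\sin s$. All the planes $H_{u_s}$ are parallel to $t$.

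Write $\tilde h(s)=h(u_s)$. For the variation of this family at time $s$, the quantity $\ell(0)$ equals
$$\omega(s)=\tilde h'(s)-c(u_s)\cdot u_s' .$$
The supporting line of $B_u$ at $X_0$ is at distance at least $\rho$ from $c(u)$. Therefore
$$\omega(0)=e\cdot(a(u)-c(u))\ge\frac{\rho}{\operatorname{diam}K}\,|a(u)-c(u)|>0 .$$
We have $\tilde h''+\tilde h\ge0$ in the sense of distributions, and $c$ is Lipschitz. So $\omega(s)\ge\omega(0)-C_1s$ for a uniform constant $C_1>0$. Put $s_1=\omega(0)/(2C_1)$. Then $\omega\ge\omega(0)/2$ on $[0,s_1]$.

We claim that $u_s\in\Omega$ for all $s\in[0,s_1]$. If not, let $s_*$ be the first exit time. The function $\Psi$ is nondecreasing on $[0,s_*)$, so $I(u_{s_*})>0$. Hence $u_{s_*}\notin U$. Also $u_{s_*}\notin U'$, because it is a limit of points of $U$. Thus Lemma 6(a) holds at $u_{s_*}$.

Let $d(s)$ be the length of the chord of $K$ through $c(u_s)$ parallel to $t$. This is a continuous function, and Lemma 6(a) gives $d(s_*)\ge d(0)$.

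Fix $s<s_*$, and let $X$ be an endpoint of this chord in coordinates adapted to $u_s$. We have $q_{\rm ev}=\lambda\psi\le0$. Taking limits of simple pairs, we obtain (15) at $X$ with $k+k'\le0$. The point $c(u_{s+\tau})$ has height $\tau\omega(s)+o(\tau)>0$ for small $\tau>0$. So $d(s+\tau)\le d(s)$ for such $\tau$, and $d$ is nonincreasing on $[0,s_*]$.

At $s=0$, the direction $t$ is the vertical axis of Lemma 6(b). There $k+k'=2\lambda/b^2<0$, so $d(\tau)<d(0)$ for small $\tau>0$. Thus $d(s_*)<d(0)$, a contradiction. This proves the claim.

Take $\hat u=u_{s_1}$. Step 1 gives $\Psi(\hat u)\ge\Psi(u)$ and
$$V(u)-V(\hat u)\ge\frac{\pi\rho^2\,\omega(0)^2}{4C_1},$$
which proves (20).

*Step 3: iteration.* Iterating (20) gives a sequence $u_i\in\Omega$ along which $\Psi$ is nondecreasing, $V$ is strictly decreasing, and
$$\sum_i|a(u_i)-c(u_i)|^2<\infty .$$
Let $u_*$ be an accumulation point. Since $V$ is bounded, $I(u_i)$ is bounded away from zero, so $I(u_*)>0$. Since $a(u_i)\in L$, we have $c(u_*)\in L$. Finally, $V(u_i)>V(u_*)$ for all $i$. This contradicts Proposition 7. ∎

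## 6. Proof of Theorem 1

### Step 1: $U$ is nonempty

Suppose that $U$ is empty. Fix $u$, and let $\mathcal A(s)$ be the area of $K\cap\{P\cdot u=s\}$. Put $s_-=-h(-u)$ and $s_+=h(u)$, so that $s_-<s_+$. Since $\pm u\notin U$, we have $\mathcal A(s)\le\mathcal A(s_+)$ for $s\le s_+$, and $\mathcal A(s)\le\mathcal A(s_-)$ for $s\ge s_-$.

By concavity of $\sqrt{\mathcal A}$, the area is constant on $[s_-,s_+]$. So the part of $K$ in this slab is a cylinder, and the open slab contains no extreme point of $K$. This holds for every $u$. But each extreme point of $K$ lies on a plane through an interior point of $L$, a contradiction.

### Step 2: each component of $U$ gives one quadric

This step is a standard incidence argument. For $P\notin L$, the convex function $u\mapsto h(u)-P\cdot u$ on $\mathbb R^3$ takes negative values. It therefore changes sign near each of its zeros. This has two consequences.

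1. The set $\{u\in S^2:P\in H_u\}$ is nowhere dense.
2. If $P\in H_u$, then every point sufficiently near $P$ lies on some $H_{u'}$ with $u'$ near $u$.

Two distinct supporting planes of $L$ with sufficiently close normals meet in a line passing close to $L$. This line meets $\operatorname{int}K$. So, for normals in a small open subset $O\subset U$, any two of the ellipses $\partial B_u$ meet in exactly two points.

By (1) above, we can choose three of these ellipses with six distinct pairwise intersection points. Add one further point on each ellipse. Some quadric passes through these nine points. It contains five points of each of the three ellipses, hence all three ellipses.

For a dense set of $u\in O$, the ellipse $\partial B_u$ meets the three chosen ones in six distinct points, so it also lies on the quadric. By continuity this holds for all $u\in O$.

A quadric containing three ellipses in distinct planes is irreducible. It is also unique, because two distinct irreducible quadrics meet in a curve of degree four.

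Fix a component $U_0$ of $U$. By connectedness, a single irreducible quadric $\mathcal Q$ contains the ellipse $\partial B_u$ for every $u\in\overline{U_0}$.

### Step 3: the quadric contains $\partial K$

For $u\in\overline{U_0}$, choose adapted coordinates in which $B_u$ is the unit disc. Then $\mathcal Q$ has an equation
$$|X-zw|^2+\alpha z^2-2\mu z=1, \tag{21}$$
with $w\in\mathbb R^2$ and $\alpha,\mu\in\mathbb R$. It is smooth at each $(X,0)\in\partial B_u$, with tangent plane
$$\{(Y,z):X\cdot Y=1+(w\cdot X+\mu)z\}.$$

If $u\in U_0$, the second consequence in Step 2 shows that a neighbourhood of $\partial B_u$ in $\partial K$ lies on $\mathcal Q$. Thus the two surfaces coincide locally, and these tangent planes support $K$. By taking limits, they support $K$ for all $u\in\overline{U_0}$.

Call $u\in\overline{U_0}$ *regular* if $K$ has a unique supporting plane at almost every point of $\partial B_u$. Every $u\in U_0$ is regular. Distinct ellipses have finite intersection, so the Anderson–Klee theorem shows that only countably many $u\in\overline{U_0}$ are not regular.

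At a regular $u$ we have $j=0$ and $q_{\rm ev}=\mu$ almost everywhere. The set $\partial U_0$ is disjoint from $U\cup U'$. Hence (17) gives
$$\mu<0\ \text{ on }U_0,\qquad \mu=0\ \text{ at regular points of }\partial U_0. \tag{22}$$

We now use the fact that a connected open subset of $S^2$ remains connected after a countable set is removed.

*Case 1: $\partial U_0$ has no regular point.* Then $\partial U_0$ is countable, so $\overline{U_0}=S^2$. Every point of $\partial K$ lies on some $H_u$. Hence $\partial K\subset\mathcal Q$.

*Case 2: some $u_0\in\partial U_0$ is regular.* Consider (21) at $u_0$, where $\mu=0$. The tangent planes above support $K$, so $K$ lies in the cylinder $|X-zw|\le1$. Since $\mathcal Q$ contains points of $K$ with $z\ne0$, we get $\alpha\ge0$.

If $\alpha=0$, then $\mathcal Q$ is a cylinder. In that case $\mu=0$ for each of its elliptic sections, contrary to (22). Thus $\mathcal Q$ is an ellipsoid with centre $o=c(u_0)\in\operatorname{int}K$.

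For any $u\in\overline{U_0}$, the centre of (21) has height $\mu/\alpha$, where $\alpha>0$. So $\mu<0$ exactly when $u$ belongs to
$$\mathcal G=\{u\in S^2:h(u)>o\cdot u\}.$$
By (22), $U_0\subset\mathcal G$ and $\mathcal G\cap\partial U_0$ is countable. The set $\mathcal G$ is open and connected: it is the union of the open hemispheres $\{u:(P-o)\cdot u>0\}$ over $P$ in the connected set $L\setminus\{o\}$. Hence $\mathcal G\subset\overline{U_0}$.

Let $P\in\partial K$, and put $L'=\operatorname{conv}(L\cup\{o\})\subset\operatorname{int}K$. The cone generated by $L'-P$ is pointed and has nonempty interior. So the normals of the supporting planes of $L'$ through $P$ span $\mathbb R^3$, and one of these planes misses $o$. That plane is $H_u$ for some $u\in\mathcal G$. Therefore $P\in\partial B_u\subset\mathcal Q$.

In both cases the closed convex surface $\partial K$ lies on an irreducible quadric, so $K$ is an ellipsoid. This proves Theorem 1 for $n=3$.

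### Step 4: higher dimensions

Let $n>3$, and let $\Pi$ be the orthogonal projection onto a three-dimensional subspace. Then $\Pi L\subset\operatorname{int}\Pi K$. If $H$ is a supporting plane of $\Pi L$, then $\Pi^{-1}H$ supports $L$. The set
$$\Pi K\cap H=\Pi(K\cap\Pi^{-1}H)$$
is therefore centrally symmetric. By the three-dimensional case, $\Pi K$ is an ellipsoid.

Thus, on every three-dimensional subspace, the odd part of the support function of $K$ is linear, and the square of its even part is a positive definite quadratic form. Additivity and the parallelogram law involve only two vectors at a time. So both statements hold on $\mathbb R^n$, and $K$ is an ellipsoid. ∎
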